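\documentclass{amsart}
\usepackage{amssymb,tikz-cd}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem*{Thm*}{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Not}[equation]{Notation}
\newtheorem{Exa}[equation]{Example}
\newtheorem{Cons}[equation]{Construction}
\newtheorem{Rem}[equation]{Remark}
\newcommand{\dmo}{\DeclareMathOperator}
\dmo{\Sp}{Sp}\dmo{\Br}{Br}\dmo{\Pic}{Pic}\dmo{\Mod}{Mod}\dmo{\Perf}{Perf}
\dmo{\End}{End}\dmo{\Hom}{Hom}\dmo{\Map}{Map}\dmo{\Fun}{Fun}\dmo{\Ind}{Ind}
\dmo{\CAlg}{CAlg}\dmo{\Ho}{Ho}\dmo{\perm}{perm}\dmo{\coker}{coker}
\newcommand{\CC}{\mathscr C}\newcommand{\DD}{\mathscr D}
\newcommand{\MM}{\mathscr M}\newcommand{\cA}{\mathscr A}
\newcommand{\cB}{\mathscr B}\newcommand{\cF}{\mathscr F}
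\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}\newcommand{\Sph}{\mathbb S}
\newcommand{\unit}{\mathbf 1}\newcommand{\bBr}{\mathbf{Br}}
\newcommand{\PrL}{\mathrm{Pr}^L_{\mathrm{st}}}\newcommand{\op}{\mathrm{op}}

\begin{document}
\setlength{\parindent}{0cm}
\setlength{\parskip}{0.8ex}
\title{The Brauer group of genuine $G$-spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a finite group $G$, one can form the Brauer group of Azumaya algebras in genuine $G$-spectra. For the trivial group it vanishes, by a theorem of Antieau and Gepner. We determine it for every $G$, up to one extension, by an exact sequence whose other terms are algebraic. The Brauer group is finitely generated, and it is infinite exactly when a subgroup of $G$ surjects onto $C_{pq}\times C_{pq}$ for distinct primes $p$ and $q$. For a $p$-group it is the Dade group modulo relative syzygies, so it vanishes for odd $p$ but not for the quaternion group of order $16$. The proof rests on the symmetric monoidal fracture square of Naumann, Pol and Ramzi.
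\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Picard, Galois and Brauer groups are three basic arithmetic invariants of a symmetric monoidal category. The last one classifies Azumaya algebras up to Morita equivalence, and so measures the twisted forms of the category. It was brought into derived algebra by To\"en \cite{Toen} and into stable homotopy theory by Baker, Richter and Szymik \cite{BRS}. Antieau and Gepner \cite{AG} calculated it for connective ring spectra, and showed in particular that the Brauer group of the sphere is zero.

Now let $G$ be a finite group and let $\Sp_G$ be the $\infty$-category of genuine $G$-spectra. Its Picard group was described by tom Dieck--Petrie \cite{tDP} and Fausk--Lewis--May \cite{FLM}, see also \cite{Krause}. Its separable commutative algebras and its Galois theory are the subject of \cite{NPRsep, NPRgal}. Kong, May and Zou \cite[Section 8]{KMZ} have recently built a Brauer $G$-spectrum out of equivariant Azumaya algebras. However, we know of no calculation of $\Br(\Sp_G)$ for a nontrivial group $G$. The argument of \cite{AG} does not carry over, since Azumaya algebras in $\Sp_G$ need not split over any \'etale extension of the coefficients.

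In this paper we carry out this calculation. Our starting point is the idea of \cite{NPR}: if one replaces complete objects by the Ind-completion of the dualizable complete objects, then a recollement becomes a pullback of \emph{symmetric monoidal} $\infty$-categories. The notion of an Azumaya algebra involves duals and is not preserved by lax monoidal functors, so this is exactly the form of glueing that the problem requires.

To state the result we need some notation. For $H\subseteq G$ put $W_H=N_G(H)/H$. Let $\Sp_{G,p}$ be the category of $G$-spectra with coefficients in the $p$-adic sphere. For a finite group $W$, let $D_p(W)$ be the group of Dade $W$-algebras over $\F_p$, and let $D_p^\Omega(W)$ be the subgroup generated by relative syzygies, see Section \ref{sec:dade}. If $W$ is a $p$-group, then $D_p(W)$ is the classical Dade group $D(W)$ of endo-permutation modules. Finally let $\pi$ be the set of primes dividing $|G|$, and form the quotients by the diagonal subgroups
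\[
\Lambda=\Z^\pi/\Z \qquad\text{and}\qquad \Gamma=\Big(\prod_{p\in\pi}\Z_p^\times\Big)/\{\pm1\}.
\]

\begin{Thm*}[\ref{thm:main}]
For every nontrivial finite group $G$ there is an exact sequence
\begin{multline*}
\bigoplus_{p\in\pi}\Pic(\Sp_{G,p})\xrightarrow{\ \delta\ }\bigoplus_{(H)}\big(\Lambda\oplus\Hom(W_H,\Gamma)\big)\longrightarrow \Br(\Sp_G)\\
\longrightarrow\bigoplus_{p\in\pi}\bigoplus_{(J)}D_p(W_J)/D_p^\Omega(W_J)\xrightarrow{\ \alpha\ }\bigoplus_{(H)}H^2(W_H,\Gamma),
\end{multline*}
where $H$ runs through the conjugacy classes of subgroups of $G$, and $J$ through those of $p$-perfect subgroups.
\end{Thm*}

We describe the groups $\Pic(\Sp_{G,p})$ and the maps $\delta$ and $\alpha$ purely in terms of modular representation theory. We do not resolve the extension of $\ker\alpha$ by $\coker\delta$ for a general group. It does not affect the following consequences. Let $\nu(H)$ be the number of primes $p$ such that $H$ surjects onto $C_p\times C_p$.

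\begin{Thm*}[\ref{thm:rank}]
The group $\Br(\Sp_G)$ is finitely generated of rank
\[
\sum_{(H)}\max(\nu(H)-1,0).
\]
\end{Thm*}

\begin{Thm*}[\ref{thm:pgroup}]
If $P$ is a $p$-group, then $\Br(\Sp_P)\cong D(P)/D^\Omega(P)$. This is zero if $p$ is odd. If $p=2$ it is elementary abelian, of rank the number of irreducible rational representations of $P$ whose endomorphism algebra is a quaternion algebra over a field other than $\Q$.
\end{Thm*}

We also give a closed formula for nilpotent groups of odd order. For example, the Brauer groups for $Q_8$, $Q_{16}$, $C_6$ and $C_{21}$ are $0$, $\Z/2$, $\Z/2$ and $\Z/6$, and the one for $C_6\times C_6$ has rank one.

Several earlier ideas enter the proof. Building invertible $G$-spectra one stratum at a time through stable module categories is due to Krause \cite{Krause}, and we adapt this to twisted categories. The homomorphism from superclass functions to the Dade group is due to Bouc \cite{Bouc04}, and its interpretation through Moore $G$-spaces to Yal\c{c}{\i}n \cite{Yalcin}. Its kernel and its variants for general finite groups are studied in \cite{BY, GY, Miller}; the part of Theorem \ref{thm:padic} which concerns the Picard group is parallel to these results. The calculations in the last section use Bouc's classification of endo-permutation modules \cite{Bouc06}.

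\subsection*{Outline}
In Section \ref{sec:azumaya} we prove that Brauer spaces turn fracture squares into pullbacks. Section \ref{sec:dade} collects the algebra of Dade groups, and Section \ref{sec:burnside} relates it to the $p$-adic Burnside category. In Section \ref{sec:isotropy} we use isotropy separation to calculate $\Br(\Sp_{G,p})$. We assemble the primes in Section \ref{sec:main} and deduce the remaining results in Section \ref{sec:calc}.

\subsection*{Notations}
\begin{enumerate}
\item Algebras are associative and modules are right modules. The dual of $X$ is $X^\vee$, and $\End(X)=X\otimes X^\vee$ for dualizable $X$.
\item Commutative ring spectra are regarded as $G$-spectra by inflation. We write $\Sph_p$ for the $p$-complete sphere and put $\Sp_{G,p}=\Mod_{\Sp_G}(\Sph_p)$. The homology of an $\Sph_p$-module $M$ is $H_*(M;k)=\pi_*(k\otimes_{\Sph_p}M)$.
\item The geometric fixed points $\Phi^H$ are always equipped with their $W_H$-action.
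\item $O^p(H)$ is the smallest normal subgroup of $H$ with quotient a $p$-group, and $H$ is \emph{$p$-perfect} if $O^p(H)=H$.
\item $C(G)$ is the group of integer valued functions on the conjugacy classes of subgroups of $G$, and $C_p(G)$ is the analogue for $p$-subgroups. For a finite $G$-set $T$, put $\omega_T(H)=1$ if $T^H\neq\emptyset$ and $\omega_T(H)=0$ otherwise. By triangularity the $\omega_{G/H}$ form a basis of $C(G)$, and those with $H$ a $p$-group form a basis of $C_p(G)$.
\end{enumerate}

\section{Azumaya algebras and fracture squares}\label{sec:azumaya}

In this section we recall the Brauer space and establish two descent results for it. We fix a rigidly-compactly generated $\CC\in\CAlg(\PrL)$.

\begin{Def}
An object $X\in\CC$ is \emph{faithful} if $X\otimes-$ is conservative. An algebra $A$ in $\CC$ is \emph{Azumaya} if it is dualizable and faithful, and the action map $A\otimes A^\op\to\End(A)$ is an equivalence. The \emph{Brauer space} $\bBr(\CC)$ is the space of $\CC$-modules in $\PrL$ which are equivalent to $\Mod_A(\CC)$ for some Azumaya algebra $A$. We put $\Br(\CC)=\pi_0\bBr(\CC)$, and abbreviate $\bBr(\Mod(R))$ to $\bBr(R)$.
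\end{Def}

\begin{Rem}\label{rem:morita}
We use the following standard facts, see \cite[Section 2]{HL}, \cite[Section 5]{GL} and \cite[Section 4.8.5]{HA}. Let $A$ be Azumaya.
\begin{itemize}
\item[(a)] Tensor product and base-change make $\bBr$ a functor to grouplike $\mathbb E_\infty$-spaces, and $\Omega\bBr(\CC)$ is the Picard space of $\CC$. The class of $A$ is zero if and only if $A\simeq\End(X)$ for a faithful dualizable $X$. Such an $X$ is unique up to tensoring with an invertible object.
\item[(b)] For a compact $A$-module $X$, the $\CC$-valued functor $\hom_A(X,-)$ commutes with base-change. We call $X$ a \emph{generator} if this functor is conservative. In that case $\End_A(X)$ is Azumaya and its module category is equivalent to $\Mod_A(\CC)$, naturally in the pair $(\Mod_A(\CC),X)$.
\item[(c)] A dualizable object is faithful if and only if the thick ideal it generates contains $\unit$. So the bimodule $A$ lies in the thick subcategory generated by the $A\otimes A^\vee\otimes Y\simeq A\otimes A\otimes Y$ with $Y$ compact. It follows that an $A$-module is compact if and only if its underlying object is, that is, $\Mod_A(\CC)^\omega=\Mod_A(\CC^\omega)$.
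\end{itemize}
\end{Rem}

\begin{Rem}\label{rem:AG}
Let $R$ be a connective commutative ring spectrum such that $\pi_0R$ is a principal ideal domain. By \cite[Corollary 7.13]{AG}, the groups $\pi_j\bBr(R)$ are $\Br(\pi_0R)$, $\Z$ and $(\pi_0R)^\times$ for $j=0,1,2$, and $\pi_{j-2}R$ for $j\geq3$. In particular $\Br(\Sph_p)=0$ and $\Pic(\Sph_p)=\Z$.
\end{Rem}

For $\kappa\in\CC^\omega$, let $\widehat\CC$ be the Ind-completion of the category of dualizable $\kappa$-complete objects. By \cite[Theorem 5.11]{NPR}, the functor $\CC\to\widehat\CC$ and the localizations away from $\kappa$ on both sides form a pullback square in $\CAlg(\PrL)$. We need two instances of this.

\begin{Exa}
Let $R$ be a commutative ring spectrum and $\CC=\Mod_{\Sp_G}(R)$. For a family $\cF$ of subgroups, let $\CC/\cF$ be the localization away from the orbits $G/H$ with $H\in\cF$. Suppose that the family $\cF'$ is obtained from $\cF$ by adding the conjugates of one subgroup $K$, and put $W=W_K$. Write $\Perf(R)^{hW}=\Fun(BW,\Perf(R))$, and let $\Perf(R)^{tW}$ be the idempotent completion of its quotient by the thick ideal generated by the induced objects. By \cite[Corollary 7.12]{NPR} there is a pullback of symmetric monoidal $\infty$-categories
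\begin{equation}\label{eq:isotropy}
\begin{tikzcd}
(\CC/\cF)^\omega\ar[r]\ar[d,"\Phi^K"'] & (\CC/\cF')^\omega\ar[d]\\
\Perf(R)^{hW}\ar[r,"q"] & \Perf(R)^{tW}.
\end{tikzcd}
\end{equation}
The spectrum of maps from $\unit$ to $qY$ is the Tate construction $Y^{tW}$, see \cite[Lemma 4.2]{Krause}. If $|G|$ is invertible in $R$, the bottom right corner is zero. By induction the geometric fixed points then give the familiar splitting
\begin{equation}\label{eq:split}
\Mod_{\Sp_G}(R)\simeq\prod_{(H)}\Fun(BW_H,\Mod(R)).
\end{equation}
\end{Exa}

\begin{Exa}
Let $n=|G|$. The square for $\CC=\Sp$ and $\kappa=\Sph/n$ is the classical arithmetic square, see also \cite[Section 7.4]{SAG}. Since $\Sp_G$ is dualizable in $\PrL$, tensoring with it preserves pullbacks, and we get a pullback
\begin{equation}\label{eq:arith}
\begin{tikzcd}
\Sp_G\ar[r]\ar[d] & \Mod_{\Sp_G}(\Sph[1/n])\ar[d]\\
\prod_{p\in\pi}\Sp_{G,p}\ar[r] & \prod_{p\in\pi}\Mod_{\Sp_G}(\Q_p).
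\end{tikzcd}
\end{equation}
\end{Exa}

The next proof glues generators in the way that To\"en \cite{Toen} does for open covers.

\begin{Prop}\label{prop:glue}
Let $\CC\simeq\DD\times_{\DD'}\CC'$ be a pullback of rigidly-compactly generated objects of $\CAlg(\PrL)$, where $\DD\to\DD'$ is the localization away from a compact object $\kappa$. Then
\[
\bBr(\CC)\simeq\bBr(\DD)\times_{\bBr(\DD')}\bBr(\CC').
\]
\end{Prop}

\begin{proof}
The comparison map is an equivalence on loop spaces because Picard spaces preserve limits. So it suffices to consider $\pi_0$. For an Azumaya algebra $A$ in $\CC$ we have $\Mod_A(\CC)\simeq\Mod_A(\DD)\times_{\Mod_A(\DD')}\Mod_A(\CC')$. Hence compatible trivializations over $\DD$ and $\CC'$ induce one over $\CC$, which proves injectivity.

A point of the target consists of $\MM=\Mod_B(\DD)$, of $\MM'=\Mod_{B'}(\CC')$, and of an identification of their base-changes to $\DD'$. Put $X'=B'\oplus\Sigma B'\in\MM'$. By the Neeman--Thomason theorem \cite[Theorem 2.1 and Corollary 0.9]{Neeman}, its image over $\DD'$ lifts to a compact object $X\in\MM$. We add to $X$ the summand $B\otimes\kappa$, which does not change its image. Now $X$ is a generator. Indeed, if $\hom_B(X,N)=0$, then $\kappa^\vee\otimes N=0$. So $N$ is local, and it vanishes because the image of $X$ generates over $\DD'$.

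The algebras $\End_B(X)$ and $\End_{B'}(X')$ are identified over $\DD'$, so they glue to an algebra $A$ in $\CC$. Each of the three conditions on an Azumaya algebra can be checked in $\DD$ and $\CC'$. Thus $A$ is Azumaya, and it maps to the given point by Remark \ref{rem:morita}(b).
\end{proof}

\begin{Lem}\label{lem:BW}
Let $W$ be a finite group whose order is invertible in $R$. Then
\[
\bBr(\Fun(BW,\Mod(R)))\simeq\Map(BW,\bBr(R)).
\]
\end{Lem}

\begin{proof}
Again the statement is clear on loop spaces. For an algebra $A$ with $W$-action, its modules in $\Fun(BW,\Mod(R))$ form the category $\Mod(A)^{hW}$, which gives injectivity on $\pi_0$. Conversely, let $W$ act $R$-linearly on $\MM=\Mod(B)$ with $B$ Azumaya. The object of $\MM^{hW}$ induced from $B$ has underlying object $\bigoplus_w w^*B$, which is a compact generator of $\MM$. Its endomorphism algebra is an Azumaya algebra with $W$-action which represents $\MM$.
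\end{proof}

\section{Dade algebras}\label{sec:dade}

In this section we record the algebraic input. By a \emph{rigid additive category} we mean an additive, idempotent complete, symmetric monoidal $1$-category in which every object is dualizable.

\begin{Def}
Let $\cA$ be a rigid additive category. An object $X$ is \emph{generating} if the evaluation $X^\vee\otimes X\to\unit$ has a section. An algebra $A$ is \emph{Azumaya} if it is generating and $A\otimes A^\op\cong\End(A)$ via the action map. Two Azumaya algebras are \emph{equivalent} if $A\otimes\End(X)\cong B\otimes\End(Y)$ for generating objects $X$ and $Y$. The equivalence classes form a group $\Br(\cA)$.
\end{Def}

\begin{Rem}\label{rem:sep}
Such an algebra $A$ is separable. Indeed, as a module over $\End(A)\cong A\otimes A^\op$ it is a retract of the free module $A\otimes A^\vee\otimes A$. The multiplication $A\otimes A^\op\to A$ has a section on underlying objects, so it also has one as a map of modules.
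\end{Rem}

The following is the usual Hochschild argument for lifting separable algebras.

\begin{Lem}\label{lem:lift}
Let $F\colon\cA\to\bar\cA$ be an additive symmetric monoidal functor of rigid additive categories which is full, conservative and essentially surjective. Assume that $\cA$ is $\Z_p$-linear with finitely generated morphism modules, and that every object is a retract of a sum of copies of one object $X_0$. Then $F$ detects generating objects and induces isomorphisms on $\Pic$ and on $\Br$.
\end{Lem}

\begin{proof}
Being full and conservative, $F$ is injective on isomorphism classes and detects split epimorphisms. So it detects generating objects, invertible objects and Azumaya algebras. By Remark \ref{rem:sep} it remains to show that a separable algebra $\bar A$ in $\bar\cA$ has a lift, unique up to isomorphism.

Let $I$ be the ideal of morphisms killed by $F$. Its powers $I^m$ under composition are stable under tensoring with objects. By conservativity, $I(X_0,X_0)$ lies in the Jacobson radical of the finite $\Z_p$-algebra of endomorphisms of $X_0$. Hence $I^m(X,Y)$ tends to zero $p$-adically for all $X$ and $Y$.

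Choose an object $A$ over $\bar A$. For each $m\geq1$, the groups $(I^m/I^{m+1})(A^{\otimes r},A)$ form a Hochschild cochain complex, with differential defined by the multiplication of $\bar A$. It is exact in positive degrees. In element notation, if $e'\otimes e''$ is a separability idempotent, a contraction sends $c$ to $e'c(e'',-,\dots,-)$.

Suppose that a lift $\mu$ of the multiplication is associative modulo $I^m$. Its associator is a $3$-cocycle, so after changing $\mu$ by an element of $I^m$ it is associative modulo $I^{m+1}$. In the limit we get an associative lift. If $u\colon\unit\to A$ lifts the unit, then the left and right multiplications $l_u$ and $r_u$ are invertible. So $l_u^{-1}u$ is a left unit and $r_u^{-1}u$ is a right unit, and the two agree.

Similarly, two associative lifts which agree modulo $I^m$ differ by a $2$-cocycle. They therefore agree modulo $I^{m+1}$ after conjugating by some $1+h$ with $h\in I^m$. The infinite composite of these automorphisms converges, which proves uniqueness.
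\end{proof}

\begin{Def}
For a finite group $W$, let $\perm_p(W)$ be the category of finite dimensional $p$-permutation $\F_pW$-modules, that is, summands of permutation modules. We put $D_p(W)=\Br(\perm_p(W))$.
\end{Def}

\begin{Rem}\label{rem:dade}
Let $P\subseteq W$ be a Sylow $p$-subgroup. A module lies in $\perm_p(W)$ if and only if $P$ permutes some basis, and it is generating if and only if $P$ fixes an element of that basis. For a $p$-subgroup $Q$, the \emph{Brauer quotient} $M(Q)$ is $M^Q$ modulo transfers from proper subgroups. The $Q$-fixed elements of a $Q$-stable basis form a basis of $M(Q)$. So $M$ is generating if and only if all $M(Q)$ are nonzero.

Since $\Br(\F_p)=0$, an Azumaya algebra in $\perm_p(W)$ is a matrix algebra with a $W$-action which is generating as a module. We call it a \emph{Dade $W$-algebra}. For $W=P$ these are the usual Dade algebras, and $D_p(P)$ is the Dade group $D(P)$ over $\F_p$, see \cite[Sections 28--29]{Thevenaz}. Every class in $D(P)$ has a representative of dimension prime to $p$, namely the endomorphism algebra of the cap of the corresponding endo-permutation module.
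\end{Rem}

A Dade $W$-algebra determines a projective representation of $W$, and hence a \emph{factor set} in $H^2(W,\F_p^\times)$.

\begin{Lem}\label{lem:inject}
The factor set and the restriction to a Sylow $p$-subgroup $P$ define an injection $D_p(W)\to H^2(W,\F_p^\times)\oplus D(P)$.
\end{Lem}

\begin{proof}
A class in the kernel has the form $\End(V)$ for an $\F_pW$-module $V$. As $\Hom(P,\F_p^\times)=0$, triviality over $P$ means that $V\otimes X$ is a permutation $P$-module for some generating $X\in\perm_p(P)$. Since $X$ has a trivial summand, $V$ is a $p$-permutation module.
\end{proof}

\begin{Cons}
For a nonempty finite $W$-set $Y$, let $\Omega(Y)$ be the kernel of the augmentation $\Z_p[Y\sqcup Y]\to\Z_p$, and put $\Omega(\emptyset)=\Z_p$. Because of the doubling, all character values of $\Omega(Y)$ are odd integers. By \cite{Alperin}, $\End(\Omega(Y)/p)$ is a Dade $W$-algebra. We define a homomorphism on the basis indexed by the $p$-subgroups $Q$:
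\[
\Psi_W\colon C_p(W)\to D_p(W),\qquad \omega_{W/Q}\mapsto[\End(\Omega(W/Q)/p)].
\]
Its image is denoted by $D_p^\Omega(W)$. For a $p$-group $P$ this is the usual subgroup $D^\Omega(P)$ generated by the relative syzygies.
\end{Cons}

We will need the following part of the classification of endo-permutation modules.

\begin{Thm}[{\cite{BT}, \cite{Bouc06}, \cite[Chapter 12]{BoucBook}}]\label{thm:bouc}
Let $P$ be a $p$-group.
\begin{itemize}
\item[(a)] The group $D(P)$ is finitely generated, of rank the number of conjugacy classes of non-cyclic subgroups of $P$.
\item[(b)] If $p$ is odd, then $D(P)=D^\Omega(P)$. If $p=2$, then over the field $\F_2$ we have $D(P)/D^\Omega(P)\cong(\Z/2)^{s}$, where $s$ is the number of irreducible rational representations of $P$ whose type is generalized quaternion of order at least $16$.
\end{itemize}
\end{Thm}

The representations in (b) are those whose endomorphism algebra is a quaternion algebra over a field other than $\Q$.

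\section{The $p$-adic Burnside category}\label{sec:burnside}

In this section we locate Dade algebras inside $\Sp_{G,p}$. Let $\cB_p\subseteq\Ho(\Sp_{G,p})$ be the full subcategory of retracts of the objects $\Sph_p[T]=\Sph_p\otimes T_+$, for finite $G$-sets $T$. It is a rigid additive category. The morphisms from $\Sph_p[T]$ to $\Sph_p[T']$ form the Grothendieck group of spans $T\leftarrow Z\to T'$, tensored with $\Z_p$. We call an $\Sph_p$-module \emph{free} if it is a finite sum of copies of $\Sph_p$.

\begin{Lem}\label{lem:heart}
A compact object $X\in\Sp_{G,p}$ lies in $\cB_p$ if and only if all $\Phi^HX$ are free.
\end{Lem}

\begin{proof}
The condition is necessary since retracts of free modules are free. For the converse, recall that by isotropy separation a $G$-spectrum is connective if and only if all its geometric fixed points are. So $X$ is connective, and so is $X^\vee\otimes N$ for every connective $N$. Choose a map to $X$ from a sum of objects $\Sph_p[G/H]$ which is surjective on the Mackey functor $\underline\pi_0$. Its fibre $N$ is connective, so $[X,\Sigma N]=0$ and the map has a section. By compactness the section factors through a finite sum.
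\end{proof}

\begin{Cons}\label{cons:F}
For $H\subseteq G$ define a symmetric monoidal functor
\[
F_H\colon\cB_p\to\perm_p(W_H),\qquad X\mapsto H_0(\Phi^HX;\F_p).
\]
It sends $\Sph_p[T]$ to $\F_p[T^H]$. It sends a span $Z$ to the matrix whose $(t,t')$-entry is the number of $H$-fixed points in the fibre $Z_{t,t'}$. Put $J=O^p(H)$. For $H$-fixed $t$ and $t'$ we have $|Z_{t,t'}^J|\equiv|Z_{t,t'}^H|$ modulo $p$. We therefore obtain a natural, monoidal and $W_H$-equivariant isomorphism
\begin{equation}\label{eq:brauerquot}
F_H(X)\cong F_J(X)(H/J).
\end{equation}
\end{Cons}

The next result is a form of the description of projective Mackey functors by Th\'evenaz and Webb \cite{TW}. We give a direct proof.

\begin{Prop}\label{prop:F}
The functor
\[
F=(F_J)\colon\cB_p\to\prod_{(J)\ p\text{-perfect}}\perm_p(W_J)
\]
is full, conservative and essentially surjective.
\end{Prop}

\begin{proof}
If $F(f)$ is invertible, then by (\ref{eq:brauerquot}) each $\Phi^Hf$ is a mod $p$ homology isomorphism between free modules. So $f$ is an equivalence.

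By duality it suffices to prove fullness for maps $\unit\to\Sph_p[T]$. Their target under $F$ is $\prod_J\F_p[T^J]^{W_J}$, which is spanned by orbit sums. Let $J$ be $p$-perfect and $t\in T^J$. Let $S$ be the stabilizer of $t$ in $N_G(J)$, and let $Q/J$ be a Sylow $p$-subgroup of $S/J$. For $p$-perfect $J'$, a coset $gQ$ is fixed by $J'$ if and only if $g^{-1}J'g\subseteq J$. Consider the span $*\leftarrow G/Q\to T$ determined by $t$. Its $J$-component is $[S:Q]$ times the orbit sum of $t$, and its $J'$-component vanishes unless $J'$ is subconjugate to $J$. As $[S:Q]$ is prime to $p$, fullness follows by induction on $|J|$.

Finally, a $W_J$-set $Y$ is contained in $(G\times_{N_G(J)}Y)^J$. So every object of the target is a retract of some $F(\Sph_p[T])$. Idempotents lift along surjections of finite $\Z_p$-algebras, so $F$ is essentially surjective.
\end{proof}

\begin{Cor}\label{cor:heart}
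The functor $F$ induces isomorphisms
\[
\Pic(\cB_p)\cong\bigoplus_{(J)}\Hom(W_J,\F_p^\times)\qquad\text{and}\qquad\Br(\cB_p)\cong\bigoplus_{(J)}D_p(W_J).
\]
An object $X\in\cB_p$ is generating if and only if $\Phi^HX\neq0$ for all $H$.
\end{Cor}

\begin{proof}
Combine Lemma \ref{lem:lift}, Proposition \ref{prop:F}, Remark \ref{rem:dade} and (\ref{eq:brauerquot}).
\end{proof}

\begin{Not}
Lifting idempotents along $F$ also gives Dress's idempotent endomorphisms $e_J$ of $\unit$. By (\ref{eq:brauerquot}), $\Phi^H(e_J)$ is $1$ if $O^p(H)$ is conjugate to $J$, and $0$ otherwise. For $X\in\Sp_{G,p}$ we put $X\langle J\rangle=e_JX\oplus(1-e_J)\unit$. The subgroups $H$ with $O^p(H)=J$ correspond to the $p$-subgroups of $W_J$, so that
\begin{equation}\label{eq:blocks}
C(G)\cong\bigoplus_{(J)}C_p(W_J).
\end{equation}
\end{Not}

\section{Isotropy separation with twists}\label{sec:isotropy}

In this section we calculate $\Br(\Sp_{G,p})$. The main point is that every Azumaya algebra is Morita equivalent to one in $\cB_p$. We construct the required generator one stratum at a time using (\ref{eq:isotropy}), and start with the bottom row of that square.

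\begin{Not}\label{not:lattice}
Let $W$ be a finite group and let $B\in\Perf(\Sph_p)^{hW}$ be an Azumaya algebra, with underlying $\Sph_p$-algebra $B_0$. Since $\Br(\Sph_p)=0$, we can choose an $\Sph_p$-linear equivalence $\theta\colon\Perf(B_0)\simeq\Perf(\Sph_p)$. For
\[
V\in\Mod_B(\Perf(\Sph_p)^{hW})\simeq\Perf(B_0)^{hW}
\]
we write $|V|$ for $\theta$ applied to the underlying $B_0$-module. We call $V$ a \emph{lattice} if $|V|$ is free.
\end{Not}

\begin{Lem}\label{lem:lattice}
Every $qB$-module in $\Perf(\Sph_p)^{tW}$ is equivalent to $qV$ for a nonzero lattice $V$.
\end{Lem}

\begin{proof}
Each $w\in W$ acts on $\Perf(\Sph_p)$, through $\theta$, by a suspension. These suspensions define a homomorphism $W\to\Z$, which must be zero. Recall that restriction to $\Perf(B_0)$ has equivalent left and right adjoints \cite[Proposition 6.7]{NPR}. Let $U$ be the image of $\theta^{-1}(\Sph_p)$ under either. Then $U$ is a lattice of rank $|W|$, and $qU=0$.

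We first show that for every $V$ there is a lattice with the same image under $q$. The module $|V|$ has a cell structure whose cells correspond to a basis of its mod $p$ homology. Say this homology lies in degrees $[a,b]$. If $a<0$, the inclusion of the bottom cells is adjoint to a map $\Sigma^aU^{\oplus r}\to V$ which is surjective on $H_a$. Its cofibre has homology in degrees $[a+1,\max(b,a+1)]$. Repeating this, we may assume that $a=0$. If $b>0$, the projection onto the top cells is adjoint to a map $V\to\Sigma^bU^{\oplus r}$ which is injective on $H_b$. Its fibre has homology in degrees $[0,b-1]$. After finitely many steps we reach a lattice, and no step changes $qV$.

Now let $T$ be a $qB$-module in $\Perf(\Sph_p)^{tW}$. It is compact by Remark \ref{rem:morita}(c). So by the Neeman--Thomason theorem it is a retract of some $qV$, and we may take $V$ to be a lattice. Let $e$ be the corresponding idempotent. The object $E=\End_B(V)\in\Perf(\Sph_p)^{hW}$ has underlying module $\End(|V|)$, which is connective. Thus we have an exact sequence
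\[
(\pi_0E)_W\to\pi_0E^{hW}\xrightarrow{\ q\ }\pi_0E^{tW}\to0.
\]
The last two terms are the endomorphism rings of $V$ and of $qV$. Hence $q$ is surjective on these, and its kernel $I$ is a finitely generated $\Z_p$-module. Let $x$ be a preimage of $e$. The commutative ring $\Z_p[x]$ is contained in $\Z_p+\Z_px+I$, so it is finite over $\Z_p$. It follows that $e$ lifts to an idempotent of $\Z_p[x]$. This splits off a summand $V_1$ of $V$ with $qV_1\simeq T$. Then $V_1\oplus U$ is the required lattice.
\end{proof}

\begin{Prop}\label{prop:reduce}
Every Azumaya algebra $A$ in $\Sp_{G,p}$ is Morita equivalent to one whose underlying object lies in $\cB_p$ and is generating there.
\end{Prop}

\begin{proof}
Choose families $\emptyset=\cF_0\subset\dots\subset\cF_m$, ending with the family of all subgroups, such that $\cF_i$ is obtained from $\cF_{i-1}$ by adding the conjugates of one subgroup $K_i$. We apply Notation \ref{not:lattice} to each $\Phi^{K_i}A$. By descending induction we construct $A$-modules $X_i$ in $(\Sp_{G,p}/\cF_i)^\omega$ such that $\Phi^{K_j}X_i$ is a nonzero lattice for all $j>i$.

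We start with $X_m=0$. Since (\ref{eq:isotropy}) is a symmetric monoidal pullback, it remains a pullback after passing to $A$-modules. Given $X_i$, Lemma \ref{lem:lattice} provides a nonzero lattice over $\Phi^{K_i}A$ with the same image in the Tate category. The two glue to the module $X_{i-1}$.

Put $X=X_0$, a compact $A$-module. If $\hom_A(X,N)=0$, then applying $\Phi^{K_i}$ shows that $\Phi^{K_i}N=0$ for all $i$, so $N=0$. Thus $X$ is a generator, and $A$ is Morita equivalent to $\End_A(X)$. Each $\Phi^{K_i}\End_A(X)$ is a nonzero matrix algebra over $\Sph_p$. We conclude by Lemma \ref{lem:heart} and Corollary \ref{cor:heart}.
\end{proof}

\begin{Cons}
By a theorem of Ramzi \cite{Ramzi}, a separable algebra in the homotopy category of an additively symmetric monoidal $\infty$-category lifts to an algebra in the $\infty$-category, and the space of lifts is simply connected. By Remark \ref{rem:sep} this applies to the Azumaya algebras of $\cB_p$, and their lifts are Azumaya in $\Sp_{G,p}$. As lifts are unique up to equivalence, we obtain a homomorphism
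\[
\rho\colon\Br(\cB_p)\to\Br(\Sp_{G,p}).
\]
\end{Cons}

We next describe the kernel of $\rho$. The following notion is modelled on \cite{Yalcin}.

\begin{Def}
A compact object $X\in\Sp_{G,p}$ is a \emph{Moore object of dimension} $f\in C(G)$ if $\Sigma^{-f(H)}\Phi^HX$ is nonzero and free for all $H$. Equivalently, $H_*(\Phi^HX;\F_p)$ is nonzero and concentrated in degree $f(H)$.
\end{Def}

\begin{Cons}\label{cons:moore}
For a finite $G$-set $T$, the cofibre $X_T$ of $\Sph_p[T\sqcup T]\to\unit$ is a Moore object of dimension $\omega_T$, and $H_*(\Phi^HX_T;\Z_p)=\Omega(T^H)$. Write $f\in C(G)$ as $\sum_{(K)}n_K\omega_{G/K}$, and put
\[
X_f=\bigotimes_{(K)}X_{G/K}^{\otimes n_K},\qquad M_H(f)=\bigotimes_{(K)}\Omega((G/K)^H)^{\otimes n_K},
\]
where negative powers mean powers of the dual. Then $X_f$ is a Moore object of dimension $f$, and $H_*(\Phi^HX_f;\Z_p)=M_H(f)$.

For any Moore object $X$, the algebra $\End(X)$ is Azumaya in $\cB_p$ by Lemma \ref{lem:heart} and Corollary \ref{cor:heart}. If $X'$ has the same dimension, then $X\otimes X'^\vee$ is a generating object of $\cB_p$, so $\End(X)$ and $\End(X')$ are equivalent. We obtain a homomorphism
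\[
\Psi_p\colon C(G)\to\Br(\cB_p),\qquad \dim X\mapsto[\End(X)].
\]
\end{Cons}

\begin{Lem}\label{lem:psi}
Under (\ref{eq:blocks}) and Corollary \ref{cor:heart} we have $\Psi_p=\bigoplus_{(J)}\Psi_{W_J}$. Moreover, the maps $\Psi_W$ commute with restriction along injective group homomorphisms.
\end{Lem}

\begin{proof}
Let $Q/J$ be a $p$-subgroup of $W_J$. Then $(G/Q)^J=N_G(J)/Q$. So $X_{G/Q}\langle J\rangle$ is a Moore object whose dimension is the basis element of $C_p(W_J)$ indexed by $Q/J$. The functor $F$ sends its endomorphism algebra to $\End(\Omega(N_G(J)/Q)/p)$ at $J$, and to $\F_p$ elsewhere. This proves the first claim.

Taking $G=W$ and $J=1$, we see that $\Psi_W(f)$ is represented by the endomorphisms of the underlying mod $p$ homology of any Moore object whose dimension extends $f$. The second claim follows, as restrictions of Moore objects are Moore objects.
\end{proof}

\begin{Thm}\label{thm:padic}
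There is an exact sequence
\[
0\to\Pic(\cB_p)\to\Pic(\Sp_{G,p})\xrightarrow{\dim}C(G)\xrightarrow{\Psi_p}\Br(\cB_p)\xrightarrow{\rho}\Br(\Sp_{G,p})\to0.
\]
In particular $\Br(\Sp_{G,p})\cong\bigoplus_{(J)}D_p(W_J)/D_p^\Omega(W_J)$.
\end{Thm}

\begin{proof}
Invertible objects are Moore objects, and those of dimension zero lie in $\cB_p$ by Lemma \ref{lem:heart}. This gives exactness at the two Picard groups. Since $\End(L)=\unit$ for invertible $L$, we have $\Psi_p\circ\dim=0$. Suppose that $\Psi_p(f)=0$. Then $\End(X_f\otimes Y)\cong\End(Y')$ for generating $Y,Y'\in\cB_p$. By uniqueness of lifts this is an equivalence of algebras in $\Sp_{G,p}$. By Remark \ref{rem:morita}(a) we get $X_f\otimes Y\simeq Y'\otimes L$ with $L$ invertible, and $\dim L=f$.

Clearly $\rho\circ\Psi_p=0$. If $\rho[A]=0$, then $A\simeq\End(X)$ for a compact object $X$. The graded endomorphism algebra of $H_*(\Phi^HX;\F_p)$ is nonzero and concentrated in degree zero for every $H$. So $X$ is a Moore object and $[A]=\Psi_p(\dim X)$. Finally $\rho$ is surjective by Proposition \ref{prop:reduce}. The last assertion follows from Lemma \ref{lem:psi}.
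\end{proof}

We finish this section with the two invariants which control the glueing of different primes. For $L\in\Pic(\Sp_{G,p})$, let $\chi_H(L)\colon W_H\to\Z_p^\times$ be the character of the action on $H_*(\Phi^HL;\Z_p)$. We regard $\F_p^\times$ as a subgroup of $\Z_p^\times$. Recall that a $p$-permutation $\F_pW$-module lifts uniquely to a summand of a permutation $\Z_pW$-module.

\begin{Lem}\label{lem:orient}
The dimension and the reductions modulo $p$ of the characters $\chi_J$, for $J$ $p$-perfect, define an isomorphism
\[
\Pic(\Sp_{G,p})\cong\ker\Psi_p\oplus\bigoplus_{(J)}\Hom(W_J,\F_p^\times).
\]
Let $H\subseteq G$ and $J=O^p(H)$.
\begin{itemize}
\item[(a)] If $L$ corresponds to $(0,(\lambda_J))$, then $\chi_H(L)$ is obtained by restricting $\lambda_J$ to $N_G(H)$.
\item[(b)] If $L$ corresponds to $(f,1)$, then $M_J(f)/p$ is a $p$-permutation module. Let $N$ be the lift of its Brauer quotient at $H/J$. Then $\chi_H(L)$ is the unique character $\chi$ with $M_H(f)\cong\chi\otimes N$.
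\end{itemize}
\end{Lem}

\begin{proof}
The isomorphism follows from Theorem \ref{thm:padic} and Corollary \ref{cor:heart}. For $Y\in\cB_p$, the module $\pi_0\Phi^HY$ is the lift of $F_H(Y)$, so (a) follows from (\ref{eq:brauerquot}). For (b), put $Y=L^{-1}\otimes X_f$, which lies in $\cB_p$. Then $F_J(Y)=M_J(f)/p$, hence $\pi_0\Phi^HY\cong N$ and $M_H(f)\cong\chi_H(L)\otimes N$. Uniqueness holds because the character of $M_H(f)$ takes odd, and so nonzero, values.
\end{proof}

For an Azumaya algebra $A$ in $\cB_p$, the ring $\pi_0\Phi^HA$ is a matrix algebra over $\Z_p$ with a $W_H$-action. Its factor set $\alpha_H(A)\in H^2(W_H,\Z_p^\times)$ depends only on the class of $A$, and it vanishes on the image of $\Psi_p$.

\begin{Lem}\label{lem:factor}
Put $J=O^p(H)$. Then $\alpha_H(A)$ is the image of the factor set of $F_J(A)(H/J)$ under $H^2(W_H,\F_p^\times)\to H^2(W_H,\Z_p^\times)$.
\end{Lem}

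\begin{proof}
We have $\Z_p^\times=\F_p^\times\times(1+p\Z_p)$, and the first component of $\alpha_H(A)$ is as claimed by (\ref{eq:brauerquot}). The second component is detected on a Sylow $p$-subgroup of $W_H$. Replacing $G$ by the preimage of this subgroup in $N_G(H)$, we may assume that $H$ and $J$ are normal and that $G/J$ is a $p$-group. By Remark \ref{rem:dade} and Corollary \ref{cor:heart}, we may then replace $A$ by an equivalent algebra for which $F_J(A)$ has dimension prime to $p$. Brauer quotients preserve the dimension modulo $p$. So $\pi_0\Phi^HA$ is a matrix algebra of size $d$ prime to $p$. Taking determinants shows that $d$ annihilates $\alpha_H(A)$, which therefore vanishes.
\end{proof}

\section{The Brauer group}\label{sec:main}

In this section we glue the $p$-adic calculations along the arithmetic square. We keep the notation $\pi$, $\Lambda$ and $\Gamma$ from the introduction.

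\begin{Thm}\label{thm:main}
For every nontrivial finite group $G$ there is an exact sequence
\begin{multline*}
\bigoplus_{p\in\pi}\Pic(\Sp_{G,p})\xrightarrow{\ \delta\ }\bigoplus_{(H)}\big(\Lambda\oplus\Hom(W_H,\Gamma)\big)\longrightarrow \Br(\Sp_G)\\
\longrightarrow\bigoplus_{p\in\pi}\bigoplus_{(J)}D_p(W_J)/D_p^\Omega(W_J)\xrightarrow{\ \alpha\ }\bigoplus_{(H)}H^2(W_H,\Gamma).
\end{multline*}
The $H$-component of $\delta((L_p)_p)$ is given by $(\dim L_p(H))_p$ and $(\chi_H(L_p))_p$, as calculated in Lemma \ref{lem:orient}. The $H$-component of $\alpha$ is the sum over $p$ of the factor sets $\alpha_H$, as calculated in Lemma \ref{lem:factor}.
\end{Thm}

\begin{proof}
Put $n=|G|$. We apply Proposition \ref{prop:glue} to (\ref{eq:arith}), and rewrite the right column using (\ref{eq:split}) and Lemma \ref{lem:BW}. This gives a pullback
\[
\begin{tikzcd}
\bBr(\Sp_G)\ar[r]\ar[d] & \prod_{(H)}\Map(BW_H,\bBr(\Sph[1/n]))\ar[d]\\
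\prod_p\bBr(\Sp_{G,p})\ar[r] & \prod_{(H)}\Map(BW_H,\prod_p\bBr(\Q_p)).
\end{tikzcd}
\]
Let $Z$ be the cofibre of $\bBr(\Sph[1/n])\to\prod_p\bBr(\Q_p)$, regarded as a map of connective spectra. We obtain a fibre sequence
\begin{equation}\label{eq:fibre}
\bBr(\Sp_G)\to\prod_p\bBr(\Sp_{G,p})\to\prod_{(H)}\Map(BW_H,\Omega^\infty Z).
\end{equation}

We calculate the homotopy groups of $Z$ using Remark \ref{rem:AG}. The map $\Br(\Z[1/n])\to\prod_p\Br(\Q_p)$ is injective by the Albert--Brauer--Hasse--Noether theorem: a class in the kernel can only ramify at the real place, and its invariants sum to zero. The maps on $\pi_1$ and $\pi_2$ are injective as well. Hence
\[
\pi_1Z=\Lambda,\qquad\pi_2Z=\Big(\prod_p\Q_p^\times\Big)/\Z[1/n]^\times\cong\Gamma,
\]
and $n$ is invertible on $\pi_jZ$ for $j\geq3$.

So the space of pointed maps from $BW_H$ to $\Omega^\infty Z$ depends only on $\tau_{\leq2}Z$. Since $\Lambda$ is torsion-free we have $H^1(W_H,\Lambda)=0$. Splitting off the base point of $BW_H$, we find
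\begin{align*}
\pi_1\Map(BW_H,\Omega^\infty Z)&=\Lambda\oplus\Hom(W_H,\Gamma),\\
\pi_0\Map(BW_H,\Omega^\infty Z)&=\pi_0Z\oplus H^2(W_H,\Gamma).
\end{align*}
The map from $\Br(\Sp_{G,p})$ to the summand $\pi_0Z$ factors through $\Br(\Sph_p)=0$. The desired sequence is now the long exact sequence of (\ref{eq:fibre}), combined with Theorem \ref{thm:padic}.

The second map in (\ref{eq:fibre}) is induced by $\Q_p\otimes_{\Sph_p}\Phi^H$. An invertible object of $\Fun(BW_H,\Mod(\Q_p))$ is classified by its degree and its character, which identifies $\delta$. The action of $W_H$ on the module category of a matrix algebra is classified by the composite $BW_H\to B\mathrm{PGL}_d(\Q_p)\to K(\Q_p^\times,2)$, that is, by the factor set. This identifies $\alpha$.
\end{proof}

\section{Calculations}\label{sec:calc}

In this section we evaluate the sequence of Theorem \ref{thm:main}. We begin with the rank, for which it is convenient to change coordinates by M\"obius inversion, as in \cite{tDP}.

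\begin{Not}
For $f$ in $C(G)\otimes\Q$ or in $C_p(G)\otimes\Q$, define a function $a_f$ in the same space by
\[
|H|\,f(H)=\sum_{K\subseteq H}a_f(K).
\]
The map $f\mapsto a_f$ is a linear automorphism, and it commutes with restriction to subgroups.
\end{Not}

\begin{Lem}\label{lem:rational}
Let $W$ be a finite group. Then $D_p(W)$ is finitely generated and $D_p^\Omega(W)$ has finite index in it. The kernel of $\Psi_W\otimes\Q$ consists of those $f$ for which $a_f$ vanishes on all non-cyclic $p$-subgroups.
\end{Lem}

\begin{proof}
Suppose first that $W=P$ is a $p$-group. The first two claims hold by Theorem \ref{thm:bouc}. Representation spheres are invertible, so their dimension functions lie in $\ker\Psi_P$. If $f(Q)=\dim V^Q$, then $a_f(Q)$ is the sum of the character of $V$ over the elements which generate $Q$. By Artin's theorem these $f$ span the space of all functions with $a_f$ supported on cyclic subgroups. By Theorem \ref{thm:bouc} and a dimension count, this space is the whole kernel.

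Thus an element $x\in D(P)\otimes\Q$ is described by coordinates $a_x(Q)$, one for each conjugacy class of non-cyclic subgroups. By Lemma \ref{lem:psi}, $a_x(Q)$ depends only on the restriction of $x$ to $Q$, compatibly with isomorphisms.

Now let $W$ be arbitrary, with Sylow $p$-subgroup $P$. By Lemma \ref{lem:inject}, $D_p(W)$ is finitely generated and embeds rationally into $D(P)$. The claim on the kernel follows from Lemma \ref{lem:psi}. If $x$ is restricted from $W$, then $a_x$ takes the same value on $W$-conjugate subgroups of $P$. So $a_x$ agrees with $a_f$ on non-cyclic subgroups for some $f\in C_p(W)\otimes\Q$. Hence $\Psi_W\otimes\Q$ is surjective.
\end{proof}

\begin{Thm}\label{thm:rank}
For every finite group $G$, the group $\Br(\Sp_G)$ is finitely generated of rank $\sum_{(H)}\max(\nu(H)-1,0)$. In particular, it is infinite if and only if a subgroup of $G$ surjects onto $C_{pq}\times C_{pq}$ for some primes $p\neq q$.
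\end{Thm}

\begin{proof}
We may assume that $G\neq1$. The source of $\alpha$ is finite by Lemma \ref{lem:rational}, and the groups $\Hom(W_H,\Gamma)$ are finite. So $\Br(\Sp_G)$ is finitely generated, and its rank is that of the cokernel of
\begin{equation}\label{eq:rank}
\bigoplus_p\ker\Psi_p\to C(G)^\pi/C(G).
\end{equation}

Let $\mathscr N_p$ be the set of subgroups $H$ with $H/O^p(H)$ non-cyclic. These are the subgroups which surject onto $C_p\times C_p$. Let $f\in C(G)\otimes\Q$, let $J=O^p(H)$, and let $f_J$ be the $J$-component of $f$ under (\ref{eq:blocks}). Sorting the subgroups $K\subseteq H$ by their image in $H/J$ gives
\[
|J|\,a_{f_J}(H/J)=\sum_{K\subseteq H,\ KJ=H}a_f(K).
\]
By Lemmas \ref{lem:psi} and \ref{lem:rational}, $f$ lies in $\ker\Psi_p\otimes\Q$ if and only if this sum vanishes for all $H\in\mathscr N_p$. For such $H$, every $K$ in the sum lies in $\mathscr N_p$ too. By induction on $|H|$, the condition therefore says that $a_f$ vanishes on $\mathscr N_p$.

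In the coordinates $a_f(H)$, the rational cokernel of (\ref{eq:rank}) thus splits as a sum over $(H)$. The summand for $H$ is the quotient of $\Q^{\{p\,:\,H\in\mathscr N_p\}}$ by the diagonal, and it has dimension $\max(\nu(H)-1,0)$.
\end{proof}

\begin{Thm}\label{thm:pgroup}
For a $p$-group $P$ there is an isomorphism
\[
\Br(\Sp_P)\cong D(P)/D^\Omega(P).
\]
This group is zero for odd $p$. For $p=2$ it is $(\Z/2)^s$, where $s$ is the number of irreducible rational representations of $P$ whose endomorphism algebra is a quaternion algebra over a field other than $\Q$.
\end{Thm}

\begin{proof}
We may assume that $P\neq1$. Then $\Lambda=0$, and $\Gamma=\Z_p^\times/\{\pm1\}$ has no $p$-torsion. So the target of $\delta$ is zero. The only $p$-perfect subgroup is the trivial one. Since $H^2(W_H,\F_p^\times)=0$, Lemma \ref{lem:factor} shows that $\alpha=0$. Now apply Theorems \ref{thm:main} and \ref{thm:bouc}.
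\end{proof}

For a nilpotent group we write $G=G_p\times G_{p'}$, where $G_p$ is the Sylow $p$-subgroup. Then $C(G)=C(G_p)\otimes C(G_{p'})$.

\begin{Cor}\label{cor:nilpotent}
If $G$ is nilpotent of odd order, then
\[
\Br(\Sp_G)\cong\coker\Big(C(G)\to\bigoplus_{p\in\pi}D(G_p)\otimes C(G_{p'})\Big)\oplus\bigoplus_{(H)}\ \bigoplus_{p\,\mid\,|H|}\Hom(W_H,\F_p^\times),
\]
where the map has components $\Psi_{G_p}\otimes1$. If $\pi=\{p,q\}$, the first summand is $D(G_p)\otimes D(G_q)$.
\end{Cor}

\begin{proof}
We may assume that $G\neq1$. The $p$-perfect subgroups $J$ are the subgroups of $G_{p'}$. For these, $W_J$ is the product of $G_p$ with a group of order prime to $p$, so $C_p(W_J)=C(G_p)$. The composite of $\Psi_{W_J}$ with the injection of Lemma \ref{lem:inject} is $(0,\Psi_{G_p})$, and $\Psi_{G_p}$ is surjective since $p$ is odd. It follows that $D_p(W_J)/D_p^\Omega(W_J)$ injects into $H^2(W_J,\F_p^\times)$, and that
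\[
C(G)/\ker\Psi_p\cong D(G_p)\otimes C(G_{p'}).
\]
As $|G|$ is odd, $H^s(W_H,\Gamma)=\bigoplus_pH^s(W_H,\Z_p^\times)$ for $s\geq1$. Looking at the components with $H=J$, we see that $\alpha$ is injective. Thus $\Br(\Sp_G)\cong\coker\delta$.

The group $\Pic(\Sp_{G,p})$ is generated by $\Pic(\cB_p)$ and by the objects $L\langle J\rangle$ with $L$ invertible and inflated from $G_p$. For the latter, every $\chi_H$ factors through a $p$-group and so is trivial. Their dimensions generate $\ker\Psi_p$, which yields the first summand. By Lemma \ref{lem:orient}(a), the group $\Hom(W_J,\F_p^\times)$ maps isomorphically to $\Hom(W_H,\Z_p^\times)$ for each $H$ with $O^p(H)=J$, and trivially to the other components. The cokernel is the sum over those $H\neq J$, which yields the second summand. The last assertion is the right exactness of the tensor product.
\end{proof}

\begin{Exa}
For odd $p$ we have $D(C_p)=\Z/2$. So for odd primes $p<q$ we find $\Br(\Sp_{C_{pq}})\cong\Z/2\oplus\Z/\gcd(p,q-1)$.
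\end{Exa}

\begin{Exa}
Let $G=C_6$, so that $\Gamma\cong(1+4\Z_2)\times\Z_3^\times$. The groups $D_2(W_J)$ vanish because $D(C_2)=0$, and $\alpha$ is injective as in the proof of Corollary \ref{cor:nilpotent}. The target of $\delta$ is $C(G)\oplus(\Z/2)^2$, where the last two coordinates $\epsilon_1$ and $\epsilon_3$ come from $H=1$ and $H=C_3$.

The group $\Pic(\Sp_{G,2})\cong C(G)$ is generated by the objects $L\langle J\rangle$, with $L$ the sphere of the trivial or of the sign representation. Its image consists of the triples $(f,\epsilon_1,\epsilon_3)$ with $\epsilon_1\equiv f(1)-f(C_2)$ and $\epsilon_3\equiv f(C_3)-f(C_6)$, and the quotient is $(\Z/2)^2$. The image of $\Pic(\Sp_{G,3})$ is given by the congruences $f(1)\equiv f(C_3)$, $f(C_2)\equiv f(C_6)$ and $\epsilon_1\equiv\epsilon_3$ modulo $2$. It maps onto the diagonal of that quotient. Hence $\Br(\Sp_{C_6})\cong\Z/2$.
\end{Exa}

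\end{document}
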